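\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newenvironment{proo}{\begin{trivlist}\item{\emph{Proof.}}}{\hfill$\square$\end{trivlist}}
\swapnumbers
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\def\ot{\otimes}
\def\K{\mathbb K}
\def\M{\mathcal M}
\def\U{\mathcal U}
\def\rD{\overline{\Delta}}
\def\ad{\triangleright}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Prim}{Prim}

\begin{document}

\title{A Stallings--Swan theorem for conilpotent Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Conilpotent Hopf algebras include enveloping algebras and the usual bialgebras of permutations, trees and surjective maps. Over an algebraically closed field of characteristic zero, we prove that such a Hopf algebra is a free associative algebra if, and only if, its global dimension is at most one. No grading, cocommutativity or finiteness is assumed, and the free generators may be chosen so that the coproduct is triangular. It follows that the primitive elements of any conilpotent coproduct on a free algebra form a free Lie algebra.
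\end{abstract}

\maketitle

\section*{Introduction}

Many of the Hopf algebras which appear in combinatorics are free, often for several algebraic structures at once. E. Burgunder, P.-L. Curien and M. Ronco proved in \cite{BCR} that the bialgebra spanned by the faces of permutohedra is a free tridendriform algebra, by constructing free generators of its primitive part. For the associative product there are general results. If a connected graded Hopf algebra is a free algebra, then in characteristic zero its primitive elements form a free Lie algebra (L. Foissy, \cite{Foi}), and its one-sided coideal subalgebras are free (B.-F. Yu and G.-S. Zhou, \cite{YZ}).

These arguments are inductions on a degree, whereas the structure theorems for bialgebras only require the coproduct to be conilpotent. It is natural to look for a criterion of freeness at that level of generality. A connected graded algebra is free precisely when its global dimension is at most one. For groups, the corresponding statement is the theorem of J. Stallings and R. Swan, see \cite{Sta} and \cite{Swa}. For cocommutative conilpotent Hopf algebras it amounts to a question of Bourbaki \cite[Ch.~II, \S2, Exercise 9]{Bou}: is a Lie algebra of cohomological dimension one free? G. Feldman \cite{Fel} settled the case of two generators, and counterexamples in characteristic $p>2$ were given in \cite{ZMU}. The case of characteristic zero is recorded as open in \cite{Zus} and in \cite[Remark 3.2]{DU}.
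\medskip

We establish the criterion for all conilpotent Hopf algebras, cocommutative or not. Let $H$ be one of them, over an algebraically closed field of characteristic zero. Theorem \ref{main} states that the following conditions are equivalent:
\begin{enumerate}
\item $H$ has global dimension at most one,
\item $H$ is a free associative algebra,
\item $H$ is freely generated by a well-ordered set, in such a way that the reduced coproduct of each generator involves only the preceding ones.
\end{enumerate}
The third condition describes all conilpotent coproducts on free algebras. The theorem also determines the Hopf subalgebras over which $H$ is freely generated. Over such a field, it removes the grading from the results of Foissy and of Yu and Zhou, and its cocommutative case answers the question of Bourbaki.
\medskip

The proof is built on \emph{linear extensions}, in which one adjoins generators subject to relations of degree one in them. It has three parts:
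\begin{enumerate}
\item a finitely generated $H$ of global dimension one is reached from the ground field by finitely many linear extensions,
\item by choosing extremal weights on the generators and adding free variables, we bring a linear extension to a form in which its module is invariant under an outer derivation,
\item such a module is filtered by modules induced from subalgebras of smaller rank, which allows an induction.
\end{enumerate}

Several steps have classical models. Proposition \ref{HNN} follows the HNN decomposition of R. Bieri and R. Strebel \cite{BS}, and Lemma \ref{rank} is a variant of D. Quillen's theorem on filtered rings \cite{Qui}. For free Lie algebras, Corollary \ref{factor} and the idea of varying the weights go back to A. A. Mikhalev and A. Zolotykh \cite{MZ} and to U. Umirbaev \cite{Umi}. The second part plays the role of the unfolding of splittings of free groups (see \cite{Swr}). The passage to infinite rank follows the pattern of \cite{Swa}.

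Sections 1 and 2 contain the material we need on modules and on triangular Hopf algebras. Extremal weights are constructed in section 3, and the third part above is carried out in section 4. Sections 5 and 6 deal with linear extensions, section 7 gives the first part, and section 8 completes the proof.

\subsection*{Notation} The field $\K$ is algebraically closed of characteristic zero. \emph{All Hopf algebras are conilpotent.} We write $S$ for the antipode, $I_A$ for the kernel of the counit $\epsilon$ of $A$, $\Delta(a)=a_{(1)}\ot a_{(2)}$, and $\rD$ for the reduced coproduct. The free product of algebras is denoted $*$. Modules are left modules unless otherwise stated, and a left coaction is written $\delta(m)=m_{(-1)}\ot m_{(0)}$.

\section{Hopf modules and Yetter--Drinfeld modules}

We use the following standard facts (see \cite{Swe}). A conilpotent bialgebra has a bijective antipode, so every subcoalgebra generates a Hopf subalgebra. A non-zero comodule has a non-zero coinvariant element. A map of conilpotent coalgebras which is injective on primitive elements is injective. The next lemma is also known (see \cite{Mas}).

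\begin{lemma}\label{free} Let $A$ be a Hopf subalgebra of $H$. Let $N$ be a left or right $A$-module, with a left or right $H$-coaction for which the action is colinear. Then $N$ is free, and any linear basis of its coinvariants is part of an $A$-basis. The same holds for a right coideal subalgebra $A$ and right coactions.\end{lemma}

\begin{proo} The action map $A\ot N^{co}\to N$ is injective, because its kernel is a subcomodule without non-zero coinvariants. Pass to the cokernel and continue by transfinite induction.\end{proo}

In particular $H$ and $H/A$ are free over $A$ on both sides, $HI_A=H\ot_AI_A$, and $HI_A=I_H$ only if $A=H$. Recall also that the tensor product of a free $H$-module with any module, in either order, is free for the diagonal action.

\begin{definition} A Hopf algebra $H$ is \emph{hereditary} if $I_H$ is a projective module. An $H$-module $M$ is \emph{bound} if $\Hom_H(M,H)=0$.\end{definition}

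Tensoring $0\to I_H\to H\to\K\to0$ with an arbitrary module shows that $H$ is hereditary if, and only if, its global dimension is at most one. The antipode exchanges left and right modules. A Hopf subalgebra $A$ of a hereditary $H$ is hereditary, since $I_A$ is a direct summand of the $A$-module $I_H$.
\medskip

A \emph{Yetter--Drinfeld module} over $A$, or YD module, is a module and comodule such that
$$\delta(am)=a_{(1)}m_{(-1)}S(a_{(3)})\ot a_{(2)}m_{(0)}.$$
This formula defines a YD module $A\boxtimes W:=A\ot W$ for any comodule $W$, and a YD module $A\ot_PM$ for any YD module $M$ over a Hopf subalgebra $P$. We regard $A$ as $A\boxtimes\K$; then $AI_P$ is a YD submodule of $A$. If $W$ is finite dimensional, $A\boxtimes W$ has a finite YD filtration with quotients $A$. The braiding $c(m\ot n)=m_{(-1)}n\ot m_{(0)}$ is $A$-linear.

For a module $N$, the cofree YD module $N^\sharp$ is $A\ot N$, with coaction $\Delta\ot Id$ and action $a(h\ot n)=a_{(1)}hS(a_{(3)})\ot a_{(2)}n$ (see \cite{Bic}). For any YD module $M$ one checks that:
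\begin{enumerate}
\item[(Y1)] $A$-linear maps $f:M\to N$ correspond bijectively to YD maps $f^\sharp=(Id\ot f)\delta:M\to N^\sharp$,
\item[(Y2)] $m\ot h\ot n\mapsto m_{(-1)}h\ot m_{(0)}\ot n$ is an isomorphism $M\ot N^\sharp\cong(M\ot N)^\sharp$,
\item[(Y3)] $a\ot h\mapsto a(h\ot1)$ is an isomorphism $A\boxtimes A\cong A^\sharp$, where the second factor $A$ is the regular comodule. So $N^\sharp$ is free when $N$ is free.
\end{enumerate}

Hopf bimodules over $A$ are equivalent to YD modules \cite{Sch}. A Hopf bimodule $\M$ corresponds to its space $M$ of right coinvariants, with the action $a\ad m=a_{(1)}mS(a_{(2)})$. We have $\M\cong M\ot A$ and $M\cong\M/\M I_A$.

\begin{lemma}\label{flat} Let $y$ be a coinvariant element of a YD module $Y$. Then
$$P=\{a\in A\mid a_{(1)}\ot a_{(2)}y=a\ot y\}$$
is a Hopf subalgebra. If $M=Am$ is a cyclic module, and $\nabla:M\to M\ot Y$ is $A$-linear with $\nabla(m)=m\ot y$, then $M=A\ot_PPm$.\end{lemma}

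\begin{proo} Clearly $P$ is a subalgebra and $\Delta(P)\subseteq A\ot P$. The bijection $z\ot b\mapsto z_{(-1)}b\ot z_{(0)}$ shows that $a\in P$ if, and only if, $a_{(1)}y\ot a_{(2)}=y\ot a$. So $\Delta(P)\subseteq P\ot A$ as well.

The map $D(a)=a_{(1)}\ot a_{(2)}y-a\ot y$ is right $P$-linear and left colinear, for the structures on the first factor of $A\ot Y$. Its image and cokernel are free over $P$ by Lemma \ref{free}. Hence the induced map $A\ot_PPm\to(A\ot_PPm)\ot Y$ has kernel $Pm$. It lifts the map $z\mapsto\nabla(z)-z\ot y$, so it sends the kernel $J$ of $A\ot_PPm\to M$ into $J\ot Y$. It also lowers the filtration induced by the coradical filtration of $A$. A non-zero element of $J$ of least filtration would therefore lie in $Pm$, which is absurd.\end{proo}

\section{Triangular Hopf algebras}

\begin{definition} A Hopf algebra $B$ is a \emph{triangular extension} of a Hopf subalgebra $A$ if $B=A*\K\langle X\rangle$ for a well-ordered set $X\subseteq I_B$ such that
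$$\rD(x)\in\bigl(A*\K\langle x'\mid x'<x\rangle\bigr)^{\ot2}\quad\text{for all }x\in X.$$
The extension is \emph{finite} if $X$ is finite. When $A=\K$ we call $B$ \emph{triangular}, of \emph{rank} $|X|=\dim I_B/I_B^2$.\end{definition}

\begin{remark}\label{indep} A subset of $I_B$ which is left linearly independent over $B$ generates a free algebra, of which it is a set of free generators. Indeed, a relation has no constant term, and grouping its words by their last letter gives shorter relations.\end{remark}

The following is the usual filtration argument (compare \cite{YZ}).

\begin{lemma}\label{sub} In a triangular Hopf algebra $B$, every one-sided coideal subalgebra $P$ is free, and every Hopf subalgebra is triangular.\end{lemma}

\begin{proo} Give a word its content as degree, and compare contents lexicographically, starting from the largest letter. This is a well-order, and $\Delta$ does not raise the total degree. By Lemma \ref{free}, or its mirror image, $I_{\gr P}$ is a direct summand of the free $\gr P$-module $I_{\gr B}$. Being graded and projective, it has a homogeneous basis, which generates $\gr P$ freely by Remark \ref{indep}. Lifts of this basis to $I_P$ generate $P$ freely. If $P$ is a Hopf subalgebra, ordering them by degree makes the coproduct triangular.\end{proo}

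In the rest of this section $A$ is triangular of finite rank. We give its generators positive integer degrees, growing fast enough that $\Delta$ does not raise the degree.

Over a free algebra, submodules of free modules are free. In the positively graded case, every minimal homogeneous generating set of such a submodule is a basis (see \cite{Coh}). So finitely generated submodules of finitely presented modules are finitely presented. By splitting off free summands, we write any finitely generated module $M$ as the direct sum of a free module and a bound module $M^b$. The \emph{bound part} $M^b$ is the common kernel of all $A$-linear maps $M\to A$. If $M$ is a YD module, then $M^b$ is a YD submodule, by (Y1) and (Y3).

The next result is essentially due to J. Lewin \cite{Lew}.

\begin{lemma}\label{lewin} Let $M$ be a finitely presented $A$-module, filtered by giving degree $0$ to a finite set of generators. Then $(\gr M)_{\geq n}$ is free for large $n$. Consequently $M$ has a free submodule of finite codimension.\end{lemma}

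\begin{proo} Write $M=L/R$, with $L$ free on the generators. A homogeneous basis of $\gr R$ lifts to a basis of $R$, so it is finite. For large $n$, the module $(\gr L)_{\geq n}$ is free on the direct sum of the spaces $x\,(\gr L)_i$, where $x$ is a generator of $A$ and $i<n\leq i+\deg x$. The same description holds for $\gr R$, so the quotient is free. Lift a homogeneous basis of it to $M$.\end{proo}

\begin{lemma}\label{flag} A YD module over $A$ which is free of finite rank has a finite YD filtration with quotients isomorphic to $A$.\end{lemma}

\begin{proo} By (Y1) and (Y3) it embeds in some $A\boxtimes W$ with $W$ finite dimensional. So it suffices to treat a finitely generated YD submodule $J$ of $A$. Lift a homogeneous basis of $\gr J$, and order it by degree. The second tensor factors of $\delta(a)-1\ot a$ have degree less than $\deg a$, so each basis element is coinvariant modulo the submodule generated by the preceding ones.\end{proo}

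\section{Extremal weights}

In this section $E$ is a triangular Hopf algebra of finite rank.

\begin{definition} A \emph{weighted basis} over $E$ of a Hopf algebra $F\supseteq E$ is a finite set $X\subseteq I_F$ with $F=E*\K\langle X\rangle$, together with real numbers $\deg x\geq1$, such that $\deg\Delta(x)\leq\deg x$ for all $x\in X$. Here $E$ has degree $0$, and $F\ot F$ carries the total degree.\end{definition}

Every finite triangular extension of $E$ has a weighted basis. A weighted basis defines a graded Hopf algebra $G=\gr F=E*\K\langle X\rangle$, with $G_0=E$.

\begin{lemma}\label{closure} Let $Q\supseteq E$ be a graded Hopf subalgebra of $G$. There is a graded Hopf subalgebra $P\supseteq Q$ such that $GI_P/GI_Q$ is the bound part of $I_G/GI_Q$. Both $E\subseteq P$ and $P\subseteq G$ are finite triangular extensions, by homogeneous elements of non-decreasing degrees.\end{lemma}

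\begin{proo} Let $J/GI_Q$ be the bound part. Then $Y=G/J$ is a graded YD module, which is an extension of $\K$ by a free module. The $G$-linear map $J\to Y\ot Y$ induced by $\Delta$ vanishes on $GI_Q$. It takes values in the kernel of $Y\ot Y\to\K$, which is free, so it is zero. Apply Lemma \ref{flat} to $M=Y$, $\nabla=\Delta$ and $m=y=1$. We get a graded Hopf subalgebra $P\supseteq Q$ with $J=GI_P$.

The module $I_G/GI_P$ is finitely generated and projective. So is the $P$-module $I_P/PI_E$: it embeds in the free module $I_G/GI_E$, and induces a direct summand of it. It remains to treat an inclusion $P\subsetneq P'$ of graded Hopf subalgebras containing $E$, where $P$ is a free algebra and $L=I_{P'}/P'I_P$ is finitely generated and projective.

Let $n$ be minimal with $P_n\neq P'_n$. The lowest component $L_n$ is the YD module of the Hopf bimodule $P'_n/P_n$ over $E$. As $L$ is graded and projective, it is induced from a graded projective $E$-module. By Lemma \ref{flag}, $L_n$ has an $E$-basis containing a coinvariant element. This gives $x\in P'_n$ with $\rD(x)\in P\ot P$, whose class generates a free direct summand of $L$. By Remark \ref{indep}, $P$ and $x$ generate $P*\K\langle x\rangle$. Replace $P$ by this algebra and repeat. The process stops, since $\dim\K\ot_{P'}L$ decreases.\end{proo}

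Lifts to $I_F$ of homogeneous free generators of $G$ over $E$ form a weighted basis, defining the same filtration. For $d\geq0$, let $F'$ be the Hopf subalgebra generated by $E$ and the $x\in X$ of degree at most $d$. Applying the lemma to $Q=\gr F'$ and lifting, we see that $F$ is a triangular extension of $F'$. In particular $F$ is a triangular extension of $E$.

\begin{proposition}\label{extremal} Let $F$ be a finite triangular extension of $E$, and $V\subseteq F$ a finite dimensional subspace. There exist $d\geq1$, a Hopf subalgebra $F'\supseteq E+V$ of which $F$ is a triangular extension, and a weighted basis $X$ of $F'$ over $E$, such that:
\begin{enumerate}
\item the elements of $X$ and of $V$ have degree at most $d$,
\item if a graded Hopf subalgebra $Q$ of $G=\gr F'$ contains $E$ and the image of $V$ in $G_d$, then $I_G/GI_Q$ is bound.
\end{enumerate}\end{proposition}

\begin{proo} Call a weighted basis \emph{good} if $V$ has degree at most $d$, and fix $d$ so that $F$ has a good basis. Among the Hopf subalgebras $F'\supseteq E+V$ which have a good basis, and over which $F$ is triangular, choose one of least rank. By the preceding paragraph, all the weights of all its good bases lie in $[1,d]$.

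For fixed generators $x_1,\dots,x_r$, the good weights $(w_i)$ are defined by inequalities of the forms $w_i\geq1$, $\sum n_iw_i\leq d$ and $\sum n_iw_i\leq w_j$, with $n_i\in\mathbb N$. If the system has a solution, then $\sum n_i\leq d$ in each inequality. So only finitely many solvable systems occur as the generators vary, and the set of all good weight vectors is compact. Choose a good basis with $\sum w_i$ maximal.

Suppose that (2) fails for $Q$. Lemma \ref{closure} gives homogeneous generators $X_1\cup X_2$ of $G$ over $E$, where $E*\K\langle X_1\rangle$ is a Hopf subalgebra containing $Q$, and $X_2\neq\emptyset$ is triangular over it. Choose $v:X_1\cup X_2\to\mathbb R$ which is zero on $X_1$, and positive and increasing so fast on $X_2$ that the coproduct of $G$ does not raise the $v$-degree. Lift these generators to $F'$, and give $x$ the weight $\deg x+\tau v(x)$. The terms of $\Delta(x)$ of former degree $\deg x$ satisfy the required inequalities, and so do the terms of former degree $d$ in a basis of $V$. The finitely many other terms satisfied them strictly. For small $\tau>0$ we get a good basis with a larger sum of weights, a contradiction.\end{proo}

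\begin{notation} For a Hopf algebra $A$, let $Z(A)$ be the right $A$-module $\Hom_A(I_A,A)$. We extend module maps on $I_A$ by $\sigma(1)=0$, so that $\sigma(ab)=a\sigma(b)+\sigma(a)\epsilon(b)$. We call $\sigma$ \emph{inner} if it is the right multiplication of $I_A$ by an element of $A$. For a Hopf subalgebra $P$, we denote by $Z(A/P)$ the set of $\sigma$ vanishing on $P$.

Given a weighted basis $X$ of $F$ over $E$, a non-zero $\sigma\in Z(F/E)$ has a degree $\max_{x\in X}(\deg\sigma(x)-\deg x)$, and a non-zero leading part $\overline\sigma\in Z(G/E)$ of that degree.\end{notation}

\begin{corollary}\label{factor} Let $P$ be a finitely generated Hopf subalgebra of a triangular Hopf algebra $A$ of finite rank. Then $A$ is a triangular extension of a Hopf subalgebra $\widehat P\supseteq P$ of finite rank, such that $Z(\widehat P/P)=0$. If $Z(A/P)\neq0$, then $\widehat P$ has smaller rank than $A$. If $I_A/AI_P$ is projective, then $\widehat P=P$.\end{corollary}

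\begin{proo} Apply Proposition \ref{extremal} to $E=\K$ and a generating space $V$ of $P$, and put $\widehat P=F'$. The leading part of a non-zero element of $Z(\widehat P/P)$ would contradict (2) for $Q=\gr P$. So $AI_{\widehat P}/AI_P$ is the bound part of $I_A/AI_P$, which gives the last two assertions.\end{proo}

\section{Rigid modules}

Let $A\neq\K$ be triangular of finite rank, filtered as in section 2. For $\sigma\in Z(A)$, let $Y_\sigma=A\oplus\K y$ be the extension of $\K$ by $A$ given by $ay=\epsilon(a)y+\sigma(a)$. It splits precisely when $\sigma$ is inner.

\begin{definition} An $A$-module $M$ is \emph{rigid} if the projection $M\ot Y_\sigma\to M$ splits only when $\sigma$ is inner.\end{definition}

Projective modules are not rigid, since the coordinate maps of the free module $I_A$ are not inner.

\begin{proposition}\label{nonrigid} A finitely presented YD module $M$ which is not rigid has a finite YD filtration with quotients of the form $A\ot_PM_P$, where $P$ is a Hopf subalgebra of rank smaller than that of $A$, and $M_P$ is a finitely presented YD module over $P$.\end{proposition}

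The proof requires three lemmas, in which $M$ is finitely presented and bound.

\begin{lemma}\label{bounded} For each finite dimensional $V_0\subseteq M$ there is a finite dimensional $V_1\subseteq M$ such that $g(V_0)\subseteq V_1\ot N$, for all modules $N$ and all $A$-linear maps $g:M\to M\ot N$.\end{lemma}

\begin{proo} Present $M$ by generators $m_j$ and relations $\sum_jp_{ij}m_j=0$. As $M$ is bound, no column of $(p_{ij})$ is zero. Let $d_j$ be the degree of the $j$th column, and minimize $\sum d_j$ by column operations. The leading parts of the columns are then right independent over $\gr A$. Otherwise one of them would be a homogeneous combination of the others, and we could lower its degree.

Filter $M$ as in Lemma \ref{lewin}, with $(\gr M)_{\geq n}$ free, and filter $M\ot N$ by its first factor. Then $\gr A$ acts on $\gr M\ot N$ through the first factor only. Let $k=\max_j(\deg g(m_j)+d_j)$. If $k\geq n+\max d_j$, the part of degree $k$ of $\sum_jp_{ij}g(m_j)=0$ is a non-trivial relation between the leading columns, with coefficients in a free module. This is impossible. So the degrees of the $g(m_j)$ are bounded independently of $g$ and $N$, and the lemma follows.\end{proo}

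\begin{lemma}\label{invariant} Suppose that $M$ is a YD module and is not rigid. There is an exact sequence of YD modules $0\to A\to Y\xrightarrow{\pi}\K\to0$, which does not split over $A$, and a YD section $\nabla:M\to M\ot Y$ of $Id\ot\pi$.\end{lemma}

\begin{proo} Note first that if a YD surjection onto a bound module has a free kernel $L$, then any $A$-linear section $s$ is colinear. Indeed, $\delta s-(Id\ot s)\delta$ is an $A$-linear map to the free module $L^\sharp$.

Let $s$ split $M\ot Y_\sigma\to M$, with $\sigma$ not inner, and let $Y\subseteq Y_\sigma^\sharp$ be the inverse image of $\K1\subseteq\K^\sharp$. It is an extension of $\K$ by $A^\sharp$. It does not split over $A$, because it maps to $Y_\sigma$. By (Y2), $s^\sharp$ is a section of $M\ot Y\to M$. By (Y3) and finite generation, we may shrink $Y$ so that the kernel $L$ of $Y\to\K$ has a finite YD filtration with quotients $A$. Among all extensions with these properties, choose one with the shortest filtration.

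Let $L'\subseteq L$ be the term with $L/L'\cong A$. Suppose that $Y/L'\to\K$ splits over $A$. The section is colinear, as $\K$ is bound. The inverse image $Y'$ of its image is then a non-split YD extension of $\K$ by $L'$, and $Y/Y'\cong A$. Since $M$ is bound and $M\ot A$ is free, the section of $M\ot Y\to M$ takes values in $M\ot Y'$. This contradicts minimality. So $Y/L'$ is the required extension, and the section is colinear by the first paragraph.\end{proo}

We say that $V\subseteq M$ is \emph{stable} if it is a subcomodule and $\nabla(V)\subseteq V\ot Y$.

\begin{lemma}\label{eigen} Every non-zero finite dimensional stable subspace $V$ contains a coinvariant element $m\neq0$ such that $\nabla(m)=m\ot y$, with $y\in Y$ coinvariant and $\pi(y)=1$.\end{lemma}

\begin{proo} We may assume that $V$ is minimal. Choose $y$ with $\pi(y)=1$, and write
$$\nabla(v)=v\ot y+\sum_ue_u(v)\ot u,\qquad\delta(y)=1\ot y+\sum_uh_u\ot u,$$
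where $u$ runs over the words in the generators of $A$, $e_u\in{\rm End}(V)$ and $h_u\in I_A$. By adding an element of $A$ to $y$, we make all the $e_u$ traceless. It suffices to prove that all the $e_u$ and $h_u$ vanish.

If not, choose $u$ of maximal degree with $(e,h):=(e_u,h_u)\neq(0,0)$, and let $\lambda:Y\to\K$ be the coefficient of $u$. For $z$ in the span of $y$ and the words of degree at most $\deg u$, we have
$$(Id\ot\lambda)\delta(z)=\lambda(z)1+\pi(z)h.\leqno(*)$$
Applying $\lambda$ to the colinearity of $\nabla$ gives
$$\delta(ev)=v_{(-1)}\ot ev_{(0)}-v_{(-1)}h\ot v_{(0)}.$$
For a coinvariant $v\neq0$ we obtain $\delta(e^nv)=\sum_k\binom nk(-h)^k\ot e^{n-k}v$. The space $\delta(V)$ is finite dimensional, so $h=0$. Thus $e$ is colinear.

Let $\nabla^2=(\nabla\ot Id)\nabla$. The difference $\nabla^2-(Id\ot c)\nabla^2$ is an $A$-linear map from $M$ to the free module $M\ot\ker(\pi\ot\pi)$, so it vanishes. Applying $\lambda$ to the last factor and using $(*)$, we get $\nabla e=(e\ot Id)\nabla$ on $V$. The eigenspaces of $e$ are therefore stable, and $e$ is a scalar by minimality. Its trace is zero, so $e=0$, a contradiction.\end{proo}
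\medskip

\centerline{\bf Proof of Proposition \ref{nonrigid}}
\medskip

Lemma \ref{flag} filters $M/M^b$ by modules induced from $\K$, and the summand $M^b$ is not rigid. So we assume that $M$ is bound, and take $Y$ and $\nabla$ as in Lemma \ref{invariant}.

Let $V_0$ be a finite dimensional subcomodule generating $M$. Let $V$ be the smallest subspace such that $\nabla^n(V_0)\subseteq V\ot Y^{\ot n}$ for all $n\geq0$, where $\nabla^{n+1}=(\nabla\ot Id)\nabla^n$. It is finite dimensional by Lemma \ref{bounded}. It is stable, because the first tensor factors of a subcomodule of $M\ot Y^{\ot n}$ span a subcomodule of $M$; to see this, cancel the coaction of $Y^{\ot n}$ with the antipode.

Take $m\in V$ and $y$ as in Lemma \ref{eigen}. By Lemma \ref{flat}, the annihilator of $m$ is generated by elements of a Hopf subalgebra on which the map $\sigma(a)=ay-\epsilon(a)y$ vanishes. We have $\sigma\neq0$, as $Y$ does not split. The annihilator is finitely generated. By Corollary \ref{factor}, it is therefore generated by elements of a Hopf subalgebra $P$ of smaller rank. Hence the YD submodule $Am$ equals $A\ot_PPm$.

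The quotient $M/Am$ is bound and inherits $\nabla$. It is generated by a stable subspace of dimension less than $\dim V$, and we conclude by induction.\hfill$\square$

\section{Linear extensions}

Let $A$ be a Hopf subalgebra of $B$. Let $B_1\supseteq A$ be an $A$-sub-bimodule which generates the algebra $B$ and satisfies
$$\Delta(B_1)\subseteq B_1\ot A+A\ot B_1.$$
Then $\M=B_1/A$ is a Hopf bimodule. Its YD module is $M\cong(B_1\cap I_B)/B_1I_A$, and there is a natural surjection $B\ot_AM\to I_B/BI_A$.

\begin{definition} We call $B$ a \emph{linear extension} of $A$ with module $M$ if this surjection is bijective.\end{definition}

Let $\U(B_1)$ be the quotient of the tensor algebra $T_A(B_1)$ in which $1\in B_1$ is identified with the unit. It is a Hopf algebra, filtered by the subcoalgebras $\U_n=B_1^n$.

\begin{lemma}\label{PBW} We have $\gr\U(B_1)=T_A(\M)$. The extension $B$ is linear if, and only if, $\U(B_1)\to B$ is bijective.\end{lemma}

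\begin{proo} Choose a basis $1,(m_i)$ of the right $A$-module $B_1$. Then $\U=\U(B_1)$ is generated by $A$ and the $m_i$, subject to the relations which express $am_i$ in this basis. The ambiguities $aa'm_i$ are resolvable, since $B_1$ is a left module. By the diamond lemma \cite{Ber}, the words in the $m_i$ form a right $A$-basis of $\U$, which proves the first assertion.

For a $\U$-module $N$, with right action through $\epsilon$, the derivations $\U\to N$ vanishing on $A$ correspond to the bimodule maps $\M\to N$. So $I_\U/\U I_A\cong\U\ot_AM$, and $\U$ is a linear extension.

Conversely, suppose that $B$ is linear, and that $n$ is minimal with $\U_n\to B$ not injective. The kernel contains a primitive element $z\neq0$. Its class in $\U\ot_AM$ comes from $\U_{n-1}\ot_AM$. This space embeds in $B\ot_AM$, because $B/\U_{n-1}$ is free over $A$. Hence $z\in\U I_A$. But $z\notin A$, and $z$ is coinvariant in $\U/A$. By Lemma \ref{free} it belongs to a right $A$-basis of $\U/A$, a contradiction.\end{proo}

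\begin{lemma}\label{steps} Let $B$ be a linear extension of $A$ with module $M$, and let $M'$ be a YD submodule. There is a Hopf subalgebra $B'$, linear over $A$ with module $M'$, over which $B$ is linear with module $B'\ot_A(M/M')$.\end{lemma}

\begin{proo} Let $B'$ be generated by the inverse image of $M'\ot A$ in $B_1$. Then $BI_{B'}/BI_A=B\ot_AM'$, so $B'$ is linear over $A$ by faithful flatness. The YD module $M''$ of $B'B_1B'/B'$ is a quotient of $B'\ot_A(M/M')$. The composite of the surjections
$$B\ot_A(M/M')\to B\ot_{B'}M''\to I_B/BI_{B'}$$
is bijective, so both are bijective. Use faithful flatness again.\end{proo}

\section{Freeness of linear extensions}

\begin{theorem}\label{linear} Let $A$ be triangular of finite rank. A hereditary linear extension $B$ of $A$, with finitely generated module $M$, is triangular of finite rank.\end{theorem}

The module $B\ot_AM=I_B/BI_A$ is finitely presented, hence so is $M$. We write $M=A\ot_PM_P$, for a Hopf subalgebra $P$ of finite rank and a YD module $M_P$ over $P$. The choice $P=A$ is always possible. We argue by induction on the rank of $P$, for all $A$ and $B$ simultaneously.

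If $P=\K$, Lemma \ref{PBW} gives $B=A*T(M_P)$, and the new generators have their reduced coproducts in $A\ot A$. From now on $P\neq\K$.
\bigskip

\centerline{\bf Reduction to an extremal presentation}
\medskip

Let $W_0$ be a finite dimensional subcomodule generating $M_P$, and lift it linearly to $B_1\cap I_B$. Then $A\oplus W_0$ is a subcoalgebra of $B$. Its coproduct makes $F=A*T(W_0)$ a finite triangular extension of $A$, which is linear with module $A\boxtimes W_0$. By Lemma \ref{PBW}, $B$ is the quotient of $F$ by the ideal generated by the kernel of $F_1\to B_1$. This kernel is a Hopf bimodule over $A$, and its YD module is induced from $R=\ker(P\boxtimes W_0\to M_P)$.

Thus $B=F/(R)$, where $R\subseteq I_F$ is a free $P$-module of finite rank for the action $\ad$, and
$$\Delta(\rho)=\rho\ot1+\rho_{(-1)}\ot\rho_{(0)}\in R\ot1+P\ot R\qquad(\rho\in R).$$

Every $\sigma\in Z(F/P)$ restricts to a $P$-linear map on $R$. We call $\sigma$ \emph{admissible} if $\sigma(R)\subseteq P$. Admissible maps separate the elements of $R$. Indeed, the maps in $Z(F/A)$ dual to a basis of $W_0$ restrict to the coordinates of the inclusion $R\subseteq P\boxtimes W_0$.

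Let $E=\widehat P\subseteq F$ be given by Corollary \ref{factor}. Apply Proposition \ref{extremal} to $E$ and a finite dimensional space generating $R$. We get $F'\supseteq R$, and $B$ is a triangular extension of $F'/(R)$. So we may replace $F$ by $F'$ and $B$ by $F'/(R)$. Admissible maps still separate $R$, as we may compose them with a left $F'$-linear retraction $F\to F'$. Now $F$ has a weighted basis $X$ over $E$, the elements of $X$ and $R$ have degree at most $d$, and $Z(F/P)=Z(F/E)$.

\begin{lemma}\label{admissible} Let $\sigma$ be admissible and $x\in X$. Then $\sigma(x)=0$ if $\deg x<d$, and $\sigma(x)\in E$ if $\deg x=d$. If $\sigma(R)=0$, then $\sigma=0$.\end{lemma}

\begin{proo} The algebra $Q$ generated by $E$ and the image of $R$ in $(\gr F)_d$ is a Hopf subalgebra. Let $\sigma\neq0$. If $\deg\sigma>-d$, or if $\sigma(R)=0$, then $\overline\sigma$ vanishes on $Q$. This contradicts Proposition \ref{extremal}.\end{proo}

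Let $J$ be the right $P$-submodule of $R^*=\Hom_P(R,P)$ formed by the restrictions of admissible maps.

\begin{lemma}\label{universal} There exist a finite dimensional $P$-comodule $W$ and a YD map $\Phi:I_F\to F\boxtimes W$, whose coordinates in a basis of $W$ are admissible and restrict to generators of $J$. The restriction of $\Phi$ is an injective YD map $\iota:R\to P\boxtimes W$.\end{lemma}

\begin{proo} We first show that $J$ is finitely generated. The maps in $Z(F/E)$ dual to the generators of degree $d$ send $R$ into $E$. Let $J_E\subseteq\Hom_P(R,E)$ be the right $E$-module which they generate. By Lemma \ref{admissible}, $J=R^*\cap J_E$. So $R^*/J$ embeds in a finitely presented right $E$-module. By Lemma \ref{lewin}, and since $E$ is free over $P$, it has a free $P$-submodule of finite codimension. That submodule is finitely generated, because finite dimensional $P$-modules are finitely presented. Hence $R^*/J$ is finitely presented.

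Choose admissible maps $\sigma_1,\dots,\sigma_l$ which restrict to generators of $J$, and put $\Phi=(\sigma_i^\sharp):I_F\to(F^\sharp)^l=F\boxtimes F^l$. It vanishes on $I_P$, and $\sigma_i^\sharp(\rho)=\rho_{(-1)}\ot\sigma_i(\rho_{(0)})$ belongs to $P^\sharp=P\boxtimes P$. The coordinates of the composite of $\Phi$ with the projection to $F\boxtimes(F/P)^l$ thus vanish on $P$ and $R$. They are zero by Lemma \ref{admissible}. Since $I_F$ is finitely generated, $\Phi$ takes values in $F\boxtimes W$ for a finite dimensional subcomodule $W$ of $P^l$.

We have $\Phi(R)\subseteq P\boxtimes W$, so the coordinates of $\Phi$ are admissible. Each $\sigma_i$ is a linear combination of them. Finally, $\iota$ is injective because $J$ separates $R$.\end{proo}
\medskip

\centerline{\bf Adding free variables}
\medskip

Let $M'=(P\boxtimes W)/\iota(R)$. Put $\Delta(w)=w\ot1+w_{(-1)}\ot w_{(0)}$ for $w\in W$. This defines Hopf algebras $\widetilde F=F*T(W)$ and $B*T(W)$. The second one is hereditary, since its augmentation ideal is the direct sum of a free module and the module induced from $I_B$. We identify $F\boxtimes W$ with $F\ad W\subseteq\widetilde F$.

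\begin{lemma}\label{stabilize} The Hopf algebra $B*T(W)$ is isomorphic to
$$C=\widetilde F/\bigl(\rho+\iota(\rho)\mid\rho\in R\bigr),$$
and $C$ is a linear extension of $F$ with module $F\ot_PM'$.\end{lemma}

\begin{proo} Define $D:F\to\widetilde F$ by $D(a)=\Phi(a_{(1)})a_{(2)}$. The linearity and the colinearity of $\Phi$ give
$$D(ab)=aD(b)+D(a)b,\qquad\Delta D=(D\ot Id+Id\ot D)\Delta.$$
Let $F^\circ$ be the Hopf subalgebra generated by $E$ and the generators of degree less than $d$. By Lemma \ref{admissible}, $D$ vanishes on $F^\circ$. For $x\in X$ of degree $d$ we have
$$\Delta(x)\in F_{\leq d}\ot E+E\ot F_{\leq d}+F^\circ\ot F^\circ.$$
Hence $D(x)\in EWE$ and $(D\ot D)\Delta(x)=0$.

It follows that $\theta(x)=x+D(x)$, for $x\in X$, defines a Hopf automorphism of $\widetilde F$ fixing $E$ and $W$. The space $F_{\leq d}$ is spanned by elements of $F^\circ$ and of the spaces $ExE$. So $\theta=Id+D$ on $F_{\leq d}$, and in particular $\theta(\rho)=\rho+\iota(\rho)$. This gives the isomorphism.

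The bimodule $F\theta(R)F\subseteq\widetilde F_1$ is a quotient of $(F\ot_PR)\ot F$, and the latter embeds in $\widetilde F_1/F$ through $\iota$. So $F\theta(R)F$ meets $F$ trivially, and $C=\U(\widetilde F_1/F\theta(R)F)$. Apply Lemma \ref{PBW}.\end{proo}

\begin{lemma}\label{notrigid} The $P$-module $M'$ is not rigid.\end{lemma}

\begin{proo} Choose a $P$-basis $\rho_1,\dots,\rho_n$ of $R$ and a basis $(w_j)$ of $W$, and write $\iota(\rho_i)=\sum_jp_{ij}\ad w_j$. The columns of $p=(p_{ij})$ generate $J\subseteq P^n$. Put
$$N_P=P^n/J={\rm Ext}^1_P(M',P),\qquad N=N_P\ot_PF.$$
Suppose that $M'$ is rigid. Then it is not projective, so $N_P\neq0$.

Extend $\sigma\in Z(F)$ to $I_{\widetilde F}$ by $\sigma(W)=0$. Let $\varphi(\sigma)\in N\ot_FC_1$ be the class of the column $(\sigma(\rho_i+\iota\rho_i))_i$. The module $I_C$ is the cokernel of the map $C^n\to C\ot_{\widetilde F}I_{\widetilde F}$ given by the relations. This map is injective, since its component along $W$ is $C\ot_P\iota$. It splits, since $C$ is hereditary. Dualizing, we find that
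$$\varphi\ \text{ induces a surjection }\ Z(F)\ot_FC\to N\ot_FC.\leqno(**)$$

We compute $\varphi$ modulo $N$. As bimodules, $\M=C_1/F=F\ot_P(M'\ot F)$, where $P$ acts diagonally on $M'\ot F$. The class of $-\varphi(\sigma)$ in $N\ot_F\M$ is the image of
$$\kappa(\sigma)=\Bigl(\sum_jp_{ij(1)}\overline w_j\ot\sigma(p_{ij(2)})\Bigr)_i\in N_P\ot_P(M'\ot F),$$
which depends only on the restriction of $\sigma$ to $P$. For $\sigma\in Z(P)$, the same column is $(\sum_jp_{ij}(\overline w_j\ot y))_i$, computed in $M'\ot Y_\sigma$. Its class is the obstruction to splitting $M'\ot Y_\sigma\to M'$. By rigidity, and because $F$ is free over $P$, the kernel $Z_0$ of $\kappa$ on $Z(F)$ is the sum of $Z(F/P)$ and the inner maps.

The map $\varphi$ vanishes on inner maps. Indeed, an inner map of $\widetilde F$ sends the relations to zero in $C$, and its values on $W$ contribute only combinations of the columns of $p$. For $\sigma\in Z(F/P)$, $\varphi(\sigma)$ is the class of $(\sigma(\rho_i))_i$ in $N$. Therefore
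$$\overline N:=N/\varphi(Z_0)=F^n/\{(\sigma(\rho_i))_i\mid\sigma\in Z(F/P)\}.$$
By the definition of $J$, the map $N_P\to\overline N$ is injective. In particular $\overline N\neq0$. As $M'\ot F$ is free over $P$, the map $\kappa$ induces an injection $Z(F)/Z_0\to\overline N\ot_F\M$.

We have $\gr C=T_F(\M)$, and $\M$ is a free left $F$-module. So the map
$$(Z(F)/Z_0)\ot_FC\to\overline N\ot_FC$$
induced by $\varphi$ raises the filtration degree of every non-zero element by exactly one. Its image contains no non-zero element of $\overline N$, which contradicts $(**)$.\end{proo}
\medskip

\centerline{\bf Proof of Theorem \ref{linear}}
\medskip

By Lemma \ref{notrigid} and Proposition \ref{nonrigid}, $M'$ has a finite filtration by YD modules induced from Hopf subalgebras of rank smaller than that of $P$. By Lemma \ref{steps}, $C$ is reached from $F$ by finitely many linear extensions, whose modules are induced from these subalgebras. All the intermediate algebras are hereditary. Applying the induction hypothesis to each extension in turn, we get that $C$ is triangular.

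By Lemma \ref{stabilize}, $B$ is isomorphic to a Hopf subalgebra of $C$. It is triangular by Lemma \ref{sub}, and its rank is finite because it is finitely generated.\hfill$\square$

\section{Finitely generated hereditary Hopf algebras}

\begin{lemma}\label{rank} Let $Q\neq0$ be a finitely generated projective module over a Hopf algebra $B$. Then $Q\neq I_BQ$.\end{lemma}

\begin{proo} For the coradical filtration, $\gr B$ is a commutative connected graded Hopf algebra \cite[\S11.2]{Swe}. It is therefore a polynomial ring \cite[\S7]{MM}, possibly in infinitely many variables, and in particular it is coherent. Let $\mathcal R=\bigoplus_jB_{\leq j}h^j$ be the Rees ring. For $c\geq1$, the ring $\mathcal R/h^c\mathcal R$ is coherent, being an iterated extension of the coherent module $\gr B$.

Write $Q=B^ne$, where $e$ is an idempotent matrix with entries in $B_{\leq c}$, and put $\tilde e=eh^c$. For the filtration induced from $B^n$, the Rees module of $Q$ consists of the elements $h^{-c}z\tilde e$, where $z\in\mathcal R^n$ and $z\tilde e\equiv0$ modulo $h^c$. By coherence, these $z$ form a finitely generated module.

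So $\gr Q$ is a non-zero finitely generated submodule of $(\gr B)^n$. It is defined over finitely many variables. Hence it has a finite resolution by graded free modules of finite rank, with positive Euler characteristic. This resolution lifts to one of $Q$, which splits. The Euler characteristic is then $\dim Q/I_BQ$.\end{proo}

Recall that a projective module over a hereditary ring is a direct sum of finitely generated modules \cite{Alb}.

\begin{proposition}\label{HNN} A finitely generated hereditary Hopf algebra $B\neq\K$ is a linear extension, with cyclic module, of a finitely generated proper Hopf subalgebra.\end{proposition}

\begin{proo} Write $I=I_B$ and $I^\infty=\bigcap_nI^n$. A finite dual basis of the projective right module $I$ maps $I^{n+1}$ into $I^n$, so $I^\infty=II^\infty$. The left ideal $I^\infty$ is projective, and Lemma \ref{rank} gives $I^\infty=0$. In particular $I\neq I^2$.

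Choose a subcoalgebra $C$ of least dimension such that $C\cap I$ maps onto $I/I^2$. Write $C=C'\oplus\K t$, where $C'$ is a subcoalgebra, $t\in I$ and $\rD(t)\in C'\ot C'$. By minimality, there is a linear form $\xi$ on $B$ which vanishes on $C'+I^2$, with $\xi(t)=1$.

The derivations $(\xi\ot Id)\Delta$ and $(Id\ot\xi)\Delta$ of $B$ agree on $C$. The space $C$ generates $B$ modulo $I^n$, and a derivation maps $I^n$ into $I^{n-1}$. Since $I^\infty=0$, the two derivations are equal to one and the same $\partial$. Its kernel $B'$ is therefore a Hopf subalgebra, and it contains $C'$. As $\partial$ is locally nilpotent and $\partial t=1$, we have $B=\bigoplus_kt^kB'$ and $[t,B']\subseteq B'$.

Choose a finitely generated Hopf subalgebra $A_0\subseteq B'$ which contains $C'$ and, together with $t$, generates $B$. Let $A_{n+1}$ be generated by $A_n$ and $[t,A_n]$. These are finitely generated Hopf subalgebras, with union $B'$. By induction,
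$$BI_{A_{n+1}}=BI_{A_0}+BI_{A_n}t.$$

The finitely presented module $I/BI_{A_0}$ is generated by $t$, so the annihilator $J$ of this generator is finitely generated. It lies in $BI_{B'}$, because $B/BI_{B'}=\K[t]$. Hence $J\subseteq BI_{A_n}$ for some $n$. Put $A=A_{n+1}$. The annihilator of $t$ in $I/BI_A$ is $J+BI_{A_n}=BI_{A_n}$.

Let $B_1=A+AtA$. Its YD module $M$ is generated by the class of $t$. This class is killed by $I_{A_n}$, since $at=ta-[t,a]$. So $B\ot_AM\to I/BI_A$ is bijective.\end{proo}

Let $H$ be hereditary and generated by a finite dimensional subcoalgebra $C$. Let $H_{(n)}$ be spanned by the products of elements of $C$ whose coradical degrees have sum at most $n$. This is a Hopf algebra filtration by finite dimensional spaces. For a Hopf subalgebra $B$, we denote by $B^{(n)}$ the Hopf subalgebra generated by $B\cap H_{(n)}$.

\begin{proposition}\label{deep} There is an integer $n_0$ such that $B^{(n+1)}$ is a linear extension of $B^{(n)}$, with finitely generated module, for all $n\geq n_0$ and all Hopf subalgebras $B$ of $H$.\end{proposition}

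\begin{proo} Let $(v_i)$ be a basis of $C\cap I_H$. As $I_H$ is projective, there exist $D_i\in Z(H)$ with $z=\sum_iD_i(z)v_i$ for all $z\in I_H$. Choose $c$ such that the $v_j$ and the $D_i(v_j)$ belong to $H_{(c)}$. Then $D_i$ raises the degree by at most $c$. Put $n_0=2c$.

We may assume that $B=B^{(n+1)}$, and we put $A=B^{(n)}$. Lift a homogeneous basis of $\gr H$ over $\gr B$ to a left $B$-basis $(t_\alpha)$ of $H$, with $t_0=1$ and the other $t_\alpha$ in $I_H$. The coordinate $\pi_\alpha:H\to B$ lowers the degree by at least $\deg t_\alpha$. Let $D$ be the map from $I_B$ to a free $B$-module whose coordinates are the $\pi_\alpha D_i$ with $\deg t_\alpha>c$. These coordinates strictly lower the degree. For $z\in I_B$ we have
$$z=\pi_0(z)=\sum_{i,\alpha}\pi_\alpha D_i(z)\,\pi_0(t_\alpha v_i),$$
and $\pi_0(t_\alpha v_i)\in I_A$ when $\deg t_\alpha\leq c$. So $\ker D\subseteq BI_A$.

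Let $(m_j)$ be a basis of $I_B\cap H_{(n+1)}$, and put $B_1=A+\sum_jAm_jA$. We have $\rD(m_j)\in A\ot A$, and the classes $\overline m_j$ generate the corresponding module $M$. The left ideal $BI_A$ is generated by linear combinations of the $m_j$ which vanish in $M$. So it suffices to show that $\sum b_jm_j=0$ implies $\sum b_j\ot\overline m_j=0$.

The coordinates of $D(m_j)$ lie in $A$, and $\sum b_jD(m_j)=0$. As $B$ is a free right $A$-module, $(b_j)$ is a left $B$-linear combination of rows $(a_j)$ over $A$ with $\sum a_jD(m_j)=0$. For such a row, $\sum a_jm_j$ belongs to $BI_A\cap B_1$. This intersection is $B_1I_A$, because $B/B_1$ is a free right $A$-module. Hence $\sum a_j\overline m_j=0$.\end{proo}

\section{Freeness of hereditary Hopf algebras}

\begin{theorem}\label{main} For a conilpotent Hopf algebra $H$ over $\K$, the following conditions are equivalent:
\begin{enumerate}
\item $H$ has global dimension at most one,
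\item $H$ is a free associative algebra,
\item $H$ is triangular.
\end{enumerate}
When they hold, $H$ is a triangular extension of a Hopf subalgebra $P$ if, and only if, $I_H/HI_P$ is projective.\end{theorem}

The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are clear, and so is the necessity of the last condition. Let $H$ be hereditary.
\bigskip

\centerline{\bf The finitely generated case}
\medskip

Suppose that $H$ is finitely generated, and take $n_0$ as in Proposition \ref{deep}. We show that every finitely generated Hopf subalgebra $B$ is triangular, by induction on $\dim(B\cap H_{(n_0)})$.

If $B^{(n_0)}\neq\K$, it is a linear extension of a finitely generated proper Hopf subalgebra $A$, by Proposition \ref{HNN}. As $A$ is proper, it does not contain $B\cap H_{(n_0)}$. So $A$ is triangular by induction, and $B^{(n_0)}$ is triangular by Theorem \ref{linear}. Proposition \ref{deep} and Theorem \ref{linear} now show that $B^{(n)}$ is triangular for all $n\geq n_0$. For large $n$, this algebra is $B$.
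\bigskip

\centerline{\bf The general case}
\medskip

We know now that all finitely generated Hopf subalgebras of $H$ are triangular. Call a Hopf subalgebra $P$ \emph{split} if $I_H/HI_P$ is projective.

\begin{lemma}\label{enlarge} Let $P$ be split and triangular. Every element of $H$ belongs to a split finite triangular extension of $P$.\end{lemma}

\begin{proo} Put $L=I_H/HI_P$, and denote by $L_A$ the image of $HI_A$ in $L$. Let $A_0$ be a finitely generated Hopf subalgebra containing the given element. There are a finitely generated direct summand $Q$ of $L$ and a finitely generated Hopf subalgebra $A\supseteq A_0$ such that $L_{A_0}\subseteq Q\subseteq L_A$.

Since $L_A$ is projective, $HI_A\cap HI_P$ is finitely generated. It lies in $HI_{P_0}$ for a finitely generated Hopf subalgebra $P_0$ of $P$. After adjoining $P_0$ to $A$, we have $L_A=HI_A/HI_{P_0}$.

Apply Corollary \ref{factor} to the subalgebra of $A$ generated by $P_0$ and $A_0$, and call the result $A'$. Then $L_{A'}$ is a direct summand of $L_A$, and $L_{A'}/L_{A_0}$ is bound. As $L/Q$ is projective, $L_{A'}\subseteq Q$. Hence $L_{A'}$ is a direct summand of $Q$, and so of $L$.

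The $A'$-module $I_{A'}/A'I_{P_0}$ embeds in $L$, so it is projective. By Corollary \ref{factor}, $A'$ is a triangular extension of $P_0$, by a finite set $X$. The image of $X$ is a basis of $L_{A'}$. By Remark \ref{indep}, $P$ and $X$ generate $P*\K\langle X\rangle$, which is the required extension.\end{proo}

Let $P$ be split and triangular. Write $L=I_H/HI_P=\bigoplus_iQ_i$, with each $Q_i$ finitely generated. Start from one index, and alternately enlarge a finite set of indices and a finitely generated Hopf subalgebra. In the limit we obtain a countably generated Hopf subalgebra $A$, such that $L_A$ is a sum of some of the $Q_i$, including the given one.

Adjoin these subalgebras to $P$ one after another. We get a continuous well-ordered chain of split Hopf subalgebras $P_\alpha$, in which $P_{\alpha+1}$ is countably generated over $P_\alpha$. Its union $P'$ satisfies $HI_{P'}=I_H$, so $P'=H$. The algebra $P_\alpha$ is split in $P_{\alpha+1}$, because $I_{P_{\alpha+1}}/P_{\alpha+1}I_{P_\alpha}$ embeds in $I_H/HI_{P_\alpha}$. Countably many applications of Lemma \ref{enlarge} inside $P_{\alpha+1}$ show, by induction on $\alpha$, that each step is a triangular extension.

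So $H$ is a triangular extension of $P$. The case $P=\K$ proves $(1)\Rightarrow(3)$. All Hopf subalgebras of $H$ are then triangular, and the last assertion of Theorem \ref{main} follows.\hfill$\square$

\begin{corollary}\label{primitives} Let $H$ be a conilpotent Hopf algebra which is free as an algebra. Then every one-sided coideal subalgebra of $H$ is free, and $\Prim(H)$ is a free Lie algebra.\end{corollary}

\begin{proo} The first assertion follows from Theorem \ref{main} and Lemma \ref{sub}. The Hopf subalgebra generated by $\Prim(H)$ is cocommutative, and it is triangular on some set $X$. The Eulerian idempotent sends $x\in X$ to a primitive element, which differs from $x$ by a polynomial in the preceding generators. So this subalgebra is freely generated by primitive elements, and $\Prim(H)$ is the free Lie algebra on them.\end{proo}

\begin{corollary} For a Lie algebra $\mathfrak g$ over $\K$, the following are equivalent: $\mathfrak g$ has cohomological dimension at most one; $U(\mathfrak g)$ is a free associative algebra; $\mathfrak g$ is a free Lie algebra.\end{corollary}

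\begin{proo} Apply Theorem \ref{main} and Corollary \ref{primitives} to $H=U(\mathfrak g)$.\end{proo}

\subsection*{Final comment} Theorem \ref{main} applies to the associative product of any conilpotent dendriform or $q$-tridendriform bialgebra, once a unit is added. It makes no assertion about freeness for the finer operations studied in \cite{BCR}.

Conilpotency is necessary, as the group algebra $\K[t,t^{-1}]$ shows. The theorem also fails in characteristic $p$, where a primitive element $x$ with $x^p=x$ generates a semisimple algebra. We used that $\K$ is algebraically closed only to find an eigenvalue in Lemma \ref{eigen}. Over an arbitrary field of characteristic zero, our proof gives the conclusions after extension of scalars to the algebraic closure; we have not proved that they descend.

\end{document}
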